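\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand\ZZ{{\mathbb Z}}
\newcommand\RR{{\mathbb R}}
\newcommand\PP{{\mathbb P}}
\newcommand\EE{{\mathbb E}}
\newcommand\cA{{\mathcal A}}
\newcommand\cG{{\mathcal G}}
\newcommand\cR{{\mathcal R}}
\newcommand\cX{{\mathcal X}}
\newcommand\df[1]{{\bf#1}}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Hyperscaling for self-avoiding polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Give a self-avoiding polygon of length $n$ on the square lattice the weight
$\mu^{-n}$, where $\mu$ is the connective constant. We prove that the
polygons of diameter at least $R$, counted up to translation, have total
weight $R^{-2+o(1)}$. This is the exponent predicted by hyperscaling. It
follows that the polygons of length at least $n$ have total weight at most
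$n^{-1+o(1)}$. The proof rests on an entropy inequality for the exchange of
tails between two doubly extendable walks that touch.
\end{abstract}

\keywords{self-avoiding polygon, self-avoiding walk, critical exponent,
hyperscaling, entropy}
\subjclass[2020]{82B41, 60K35, 05C30}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\sigma_n$ be the number of $n$-step self-avoiding walks (SAWs) from the
origin of $\ZZ^2$, and let $p_n$ be the number of \df{polygons} of length
$n$, that is, of $n$-cycles up to translation. Hammersley showed in 1961
\cite{Ham} that
$$
\lim_{n\to\infty}p_{2n}^{1/2n}=\lim_{n\to\infty}\sigma_n^{1/n}=:\mu .
$$
Forward, backward and doubly extendable SAWs also have growth rate $\mu$.
Grimmett, Holroyd and Peres \cite{GHP} proved this for general
quasi-transitive graphs, and drew attention to the finer asymptotics on the
square lattice. Such asymptotics should be governed by critical exponents.
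In this article we determine one of these exponents.

\begin{theorem}\label{main}
The following hold for polygons on $\ZZ^2$.
\begin{enumerate}
\item[\rm(i)] As $R\to\infty$,
$$
\sum_{P:\ \diam P\ge R}\mu^{-|P|}=R^{-2+o(1)} .
$$
\item[\rm(ii)] As $n\to\infty$, $\sum_{m\ge n}p_m\mu^{-m}\le n^{-1+o(1)}$.
\end{enumerate}
\end{theorem}

It is believed that $p_n\approx n^{\alpha-3}\mu^n$ for even $n$, and that a
polygon of length $n$ has diameter about $n^\nu$, with $\alpha=\frac12$ and
$\nu=\frac34$; see \cite{LSW,MS}. Part (i) is the hyperscaling relation
$2-\alpha=2\nu$, in a form that does not presuppose the existence of $\alpha$
or $\nu$. Part (ii) follows from (i), since a polygon of length $n$ has
diameter at least $\sqrt n-1$. It implies that
$p_n\le n^{-2+\epsilon}\mu^n$ outside a set of $n$ of density zero. It also
implies that the SAWs of length at most $n$ between two neighbouring vertices
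have critical weight $n^{o(1)}$.

Madras \cite{Mad} proved that $p_n\le Cn^{-1/2}\mu^n$, and Hammond
\cite{Hd} that $p_n\le n^{-3/2+o(1)}\mu^n$ for typical $n$. Both slide one
polygon along another, which gains one factor of the diameter.
Theorem~\ref{main} supplies the second factor and shows that no further power
can be gained. A polynomial lower bound along a subsequence appears in
\cite{DGHM}. For recent estimates on square-lattice walks see
\cite{APPP,Lu}. On the hexagonal lattice one has the observable of
\cite{DS}, and the exponent $\nu=\frac34$ has been announced \cite{OAI}. We
use no integrable structure.

Two related problems remain open. Part (ii) falls just short of the
finiteness of the critical two-point function. Nor do we decide the question
of \cite{GHP} whether a positive proportion of SAWs on $\ZZ^2$ are extendable.

The main new tool is Lemma~\ref{switch}. When two walks touch we may exchange
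their tails, but the result may have very many preimages. For doubly
extendable walks, planarity makes two such exchanges commute, and this allows
us to reduce the loss to a power of $\log R$. The use of commutation is in the
spirit of Pl\"unnecke's inequality \cite[Sect.~6.5]{TV}. In
Section~\ref{sec:cut} we deduce that a walk may be cut at a turning point at
similar cost. The idea that avoidance at a turning point offsets a renewal
factor is due to Lu \cite{Lu}, and the folds at which we cut are the zigzags
of \cite{DH}. In Sections~\ref{sec:tame} and~\ref{sec:crest} we cut a polygon
into many arches, and slide a second arch around each. This shows that their
total displacement is spread over an area $R^{2-o(1)}$, which gives the upper
bound (Section~\ref{sec:upper}). The lower bound is a gluing construction
(Section~\ref{sec:lower}).

\section{Preliminaries}\label{sec:def}

Throughout, $R$ is large, $L=\log R$ and $K=\lceil e^{\sqrt L}\rceil$. Thus
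$K=R^{o(1)}$, while $K$ exceeds every power of $L$. Constants $c,C>0$ may
change from line to line, and we ignore rounding. A walk or polygon $\omega$
has \df{weight} $w(\omega)=\mu^{-|\omega|}$. Weights of sets are summed up to
translation, unless the walks have been given positions.

A \df{frame} is a pair of coordinates $(x,y)$ for $z\in\ZZ^2$ which equals
$(z_1,z_2)$ or $(z_1-z_2,z_1+z_2)$, up to signs and order. Words such as
`height' and `right' refer to the current frame. In any frame, a step changes
$y$ by at most $1$, and reflections in horizontal and vertical lines through
vertices preserve the lattice. We write $y_i=y(\omega_i)$.

A SAW $(\omega_0,\dots,\omega_n)$ is a \df{bridge} if $y_0\le y_i\le y_n$ for
all $i$. Its \df{height} is $y_n-y_0$. A \df{level} is a line on which $y$ is
a half-integer, and a \df{cut edge} is an edge which alone crosses its level.
A \df{zone} is either the trivial walk or a bridge followed by an upward step.
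Zones factorize uniquely into zones with one cut edge, and these have total
weight at most $1$ by the definition of $\mu$ (see \cite{Kes}). The weight
$Z(r)$ of the zones of height less than $r$ is therefore a renewal function.
It is subadditive, so
\begin{equation}\label{Z}
1\le Z(r)\le r,\qquad Z(r')\le 2(r'/r)Z(r)\quad(r'\ge r\ge1).
\end{equation}
Bridges of height at most $r$ have weight at most $CZ(r)$. The set of all
bridges has infinite weight \cite{HW,Kes}.

A \df{fold} of a bridge is a pair of times $s<t$ such that
$y_s=\max_{i\le t}y_i$, $y_t=\min_{i\ge s}y_i$, $y_s>y_t$, and
$y_s>y_i>y_t$ for $s<i<t$. Its \df{depth} is $y_s-y_t$. Distinct folds occupy
disjoint time intervals. If $i<j$ and $y_i>y_j$, there is a fold with
$y_s\ge y_i$ and $y_t\le y_j$: among pairs $s<t$ satisfying these inequalities,
maximize $y_s-y_t$ and then minimize $t-s$. All these notions apply, after
reflection, to descending bridges.

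A \df{zigzag} is a SAW or polygon divided into \df{slopes}, which are
alternately ascending and descending bridges of positive height. At each
turning vertex we require one of the two adjacent slopes to have no other
vertex at that height. Splitting a slope at a fold gives another zigzag, and
the three new slopes have height at least the depth of the fold.

Let $H$ and $I$ denote entropy and mutual information. If a random object $X$
consists of walks of total length $|X|$, possibly with other data, set
$$
F(X)=H(X)-\EE|X|\log\mu .
$$
Define $F(X\mid Y)$ in the same way from $H(X\mid Y)$. If $X$ takes values in
$\cX$ then $F(X)\le\log w(\cX)$, with equality when its law is proportional to
$w$. We shall use the Kaimanovich--Vershik inequality \cite{KV}: for
independent $Y,\gamma_1,\dots,\gamma_j$ in $\ZZ^2$,
\begin{equation}\label{KV}
H(Y+\gamma_1+\dots+\gamma_j)-H(Y)\le\sum_i\bigl[H(Y+\gamma_i)-H(Y)\bigr].
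\end{equation}

\section{Switching}\label{sec:switch}

In this section walks have positions. Fix a strip $S=\{b\le y\le b'\}$ and a
square $Q$ of side at most $R^3$. A \df{lower walk} is a SAW in
$Q\cap\{y\le b'\}$ that meets $S$, has both ends below $S$, and is doubly
extendable in the following sense. Its part between the first and last visits
to $S$ extends to a doubly infinite simple curve, by two arcs below $S$ along
which $y\to-\infty$. We require that this curve has the half-plane above $S$ on
its left, and say that it runs \df{rightwards}. An \df{upper walk} is defined by
reflecting these conditions in the middle line of $S$.

A \df{contact} $(A,A',e)$ consists of a lower walk, an upper walk disjoint from
it, and an edge $e\subset S$ joining them. The endpoints of $e$ divide each
walk into a \df{head} and a \df{tail}. Given a random contact, a \df{crossing}
is a SAW consisting of a head, a path in $S\cap Q$, and a tail, where one of
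the head and tail belongs to a lower walk and the other to an upper walk. They
may come from different values of the contact. A \df{source} is a possible
value of $A$ or $A'$.

\begin{lemma}\label{switch}
Let $(A,A',e)$ be a random contact with $I(A;A')\le L^2$, whose sources have
total weight at most $e^{L^2}$. Suppose the crossings have weight, up to
translation, at most $T\in[R^{-2},R^2]$. If $u$ and $v$ are the first and last
vertices of $A$, then
$$
F(A)+F(A')\le H(u)+H(v)+2\log T+C\log L .
$$
\end{lemma}

We first describe the exchanges. A \df{head link} $(P,s,P',s')$ consists of two
crossings and two numbers in $\frac12\ZZ$ with the following properties.
\begin{itemize}
\item The initial segments $p,p'$ of lengths $\lfloor s\rfloor,\lfloor s'\rfloor$
are the two heads of one contact, with edge $e$ say.
\item The number $s$ is a non-integer if and only if $P$ traverses $e$
immediately after $p$. The same holds for $s'$ and $P'$.
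\item Replace $p$ by $p'$ in $P$, deleting $e$ if $s\notin\ZZ$ and inserting
it otherwise. The result is a source. The same holds for $P'$.
\end{itemize}
We call this operation \df{switching the head}. Tail links $(P,t,P',t')$ are
defined likewise, the tail of $P$ beginning at time $\lceil t\rceil$.

\begin{lemma}\label{commute}
Let $P$ belong to a head link at $s$ and to a tail link at $t\ge s$, possibly
with different partners. Switching both its head and its tail gives a crossing
$P^*$. Switching back the head of $P^*$ gives the source obtained by switching
the tail of $P$, and vice versa.
\end{lemma}

\begin{proof}
Let $p,f$ be the old head and tail, and $\hat p,\hat f$ the new ones. If
$s=t\notin\ZZ$, then $P=pef$, and $P^*$ means $\hat p$, then $e$ reversed, then
$\hat f$. Otherwise the two operations concern disjoint sets of edges of $P$.
In either case the last assertion is immediate. The part of $P$ that is
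retained lies in both a lower and an upper walk, hence in $S\cap Q$.

It remains to prove self-avoidance. The walk $\hat p$ avoids $p$, and forms a
SAW with the rest of $P$. Thus it meets $P$ only where it is attached, and the
same is true of $\hat f$. These two walks can meet each other only in $S$.

Suppose $P$ ascends, the other case being symmetric. Extend the upper source
containing $\hat p$ and $f$, and the lower source containing $p$ and $\hat f$,
as in the definition. This turns $p,f,\hat p,\hat f$ into infinite arcs, and
$P$ into a doubly infinite simple curve, without changing anything in $S$. The
arcs $\hat p$ and $\hat f$ still avoid $P$ except where attached. The arc $p$
comes from far below, so it lies on the right of the upper source. By the
cyclic order of the three arcs at the point of attachment, $\hat p$ lies on
the left of $P$. Similarly, $f$ lies on the left of the lower source, so
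$\hat f$ lies on the right of $P$. Hence $\hat p$ and $\hat f$ do not meet off
$P$, and $P^*$ is self-avoiding.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{switch}]
Let $\lambda=F(A)+F(A')-H(u)-H(v)-2\log T$. We may assume $\lambda>0$, so that
$F(A,A')\ge-2L^2$. Let $M=\lceil L^6\rceil$.

An \df{array} is a sequence $(X_i)_{i\in\ZZ}$ in which each entry is empty or
is a triple $(P_i,s_i,t_i)$ with $s_i\le t_i$. The crossings $P_i$ ascend for
one parity of $i$ and descend for the other. When both are non-empty, entries
$2k$ and $2k+1$ must form a head link, and entries $2k-1$ and $2k$ a tail link.
For $0\le j\le L^2$ we construct a random array, invariant in law under even
shifts, with two properties.
\begin{itemize}
\item[(a)] Empty entries have density at most $3j^2/M$, and empty entries
followed by non-empty ones have density at most $j/M$.
\item[(b)] For each link, on the event that it is present, the laws of its two
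sources are bounded above, as measures, by the laws of $A$ and $A'$.
\end{itemize}
For $j=0$, sample one contact and alternate the two crossings obtained by
joining a head to the other tail through $e$. Take $s_i=t_i$ at the midpoint
of $e$.

To pass from $j$ to $j+1$ we first resample. Given $P_i$, write $(s_i,t_i)$ as
a function of a uniform variable on $[0,1)$, with $s_i$ non-decreasing. Divide
$[0,1)$ into $M$ equal intervals and choose one at random. Read $s_i$ from a
uniform point of this interval, and $t_i$ from an independent uniform point of
the cyclically next interval. This preserves the laws of $(P_i,s_i)$ and
$(P_i,t_i)$, and gives
$$
\PP(s_i>t_i)\le 1/M,\qquad I(s_i;t_i\mid P_i)\le\log M .
$$
Form the Markov chain
$\dots,(P_0,t_0),(P_0,s_0),(P_1,s_1),(P_1,t_1),(P_2,t_2),\dots$
from these couplings and the old laws of the links, allowing empty values.
Now empty the entries with $s_i>t_i$, and then all neighbours of empty entries.
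Replace each remaining $P_i$ by $P_i^*$. By Lemma~\ref{commute} this is an
array. Its head links have the sources of the old tail links, and vice versa,
so (b) persists. Property (a) persists also.

We next estimate the entropy of the Markov chain. Let $V_i$ be $P_i$ with its
tail switched if its tail link is present, and $P_i$ otherwise. Write
$s=(s_0,s_1)$, and for $W=P$ or $V$ let
$$
G(W)=H(W_0,W_1,s)-H(W_0)-H(W_1)=H(s\mid W_0,W_1)-I(W_0;W_1).
$$
Let $h=H(P_1,t_1,P_2,t_2)=H(V_1,t_1,V_2,t_2)$. By the Markov property, the
entropy per period is at least $h+G(P)-2\log M$. On the other hand, the
sequence $(V_i,s_i,t_i)$ determines the chain. By the chain rule, the entropy
per period is at most
$$
H(V_1,s\mid V_0)+H(V_2,t_1,t_2\mid V_1)=G(V)+h .
$$
Therefore
\begin{equation}\label{G}
G(P)\le G(V)+2\log M .
\end{equation}

Let $J$ be the event that entries $0$ and $1$ of array $j$ are non-empty, and
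let $E_j$ be $\PP(J)$ times the value of $F$ for their link conditioned on $J$.
Define $J'$ and $E_{j+1}$ likewise. By (a), both events have probability
$1-O(L^{-2})$.

Condition on which of $P_0,P_1$ are empty. This changes $G(P)$ by $O(1)$, and
the conditional value of $G$ is non-negative off $J$. On $J$, the start of one
crossing and the end of the other are the ends of the lower source of the
link. By (b) and the definition of $T$,
$$
G(P)\ge E_j-H(u)-H(v)-2\log T-C .
$$
Similarly, condition $G(V)$ on whether $J'$ occurs. Off $J'$ its value is at
most $CL$. On $J'$, the walks $V_0,V_1$ are the sources of the new head link,
and this link determines them and the integer parts of $s_0,s_1$. By (b), the
law of $A$ is a mixture of the conditional law of the lower source, with
coefficient $\PP(J')$, and a law whose value of $F$ is at most $L^2$. The same
holds for $A'$. Hence
$$
G(V)\le E_{j+1}-F(A)-F(A')+C .
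$$
With \eqref{G} this gives $E_{j+1}\ge E_j+\lambda-2\log M-C$. Since
$E_0\ge-CL^2$ and $E_j\le CL$ for all $j$, summing over $j$ yields
$\lambda\le 2\log M+C$.
\end{proof}

\section{Cutting}\label{sec:cut}

A \df{hairpin} is a SAW formed by an ascending and a descending bridge, whose
common vertex is its first or last highest vertex. We require that it extends
to a doubly infinite simple curve by two arcs along which $y\to-\infty$,
neither rising above the endpoint where it begins.

\begin{lemma}\label{hairpin}
For $r\le 100R$, hairpins of diameter at most $R^2$ whose two bridges have
height at most $r$ have weight at most $L^CZ(r)$.
\end{lemma}

\begin{proof}
The claim is trivial for hairpins in which one bridge has height less than
$128$. By symmetry we may suppose that the first bridge is the taller and that
the extension runs rightwards. Consider the class $\cX$ in which the two
heights lie in $[jh,(j+1)h)$ and $[h,2h)$, where $h\ge128$ is a power of $2$.

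Choose $A\in\cX$ with probability proportional to its weight, and place its
apex uniformly in $[0,R^2]\times[0,h/2]$. Let $A'$ be an independent copy,
reflected in a horizontal line, with its apex one upward step from that of $A$.
This is a contact for $S=\{-1\le y\le h/2+1\}$. Every crossing is a bridge with
height in $[jh,(j+4)h]$. Let $T_j$ be the weight of all such bridges. We have
$$
F(A)=F(A')=\log\bigl(w(\cX)hR^2\bigr)+O(1),\qquad
H(u),H(v)\le\log(hR^2)+C .
$$
Lemma~\ref{switch} gives $w(\cX)\le L^C(T_j+R^{-2})$. Sum over $j$ and $h$.
\end{proof}

To \df{trim} the start of a bridge at \df{range} $r$, choose a height uniformly
from $\{y_0,\dots,y_0+r-1\}$, called the \df{mark}. Remove the zone that ends
with the last cut edge below the mark, if there is one. What remains is the
\df{core}. If a core occupies $k$ heights before its first cut edge, then the
chance of obtaining it is at most $\phi=\min\{1,k/r\}$. The other end is
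trimmed in the same way, and then $\phi$ is a product of two such factors.

For a set $\cX$ of bridges, let $\cX^+$ consist of their cores with arbitrary
zones, of height less than the range, attached at the trimmed ends. A member of
$\cX^+$ and a mark within $2r$ of the end determine the zone that was attached
there. Thus
\begin{equation}\label{core}
\sum_{\text{cores}}w\phi\le w(\cX^+)\prod_{\text{trimmed ends}}\frac2{Z(r)} .
\end{equation}

\begin{lemma}\label{cut}
Consider open zigzags of diameter at most $R^2$, with $k$ slopes belonging to
$\cX_1,\dots,\cX_k$. Give the $i$th turning vertex a range $r_i\le100R$, such
that either $r_i=1$ or both adjacent slopes have height at least $4r_i$. These
zigzags have weight at most
\begin{equation}\label{cutbound}
\prod_{i=1}^kw(\cX_i^+)\prod_{i=1}^{k-1}\frac{L^C}{Z(r_i)} .
\end{equation}
If outer ends are also trimmed, the sum of $w\phi$ over the resulting walks
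obeys the same bound with a factor $2/Z(r)$ for each such end.
\end{lemma}

\begin{proof}
Trim both slopes at each turning vertex. The two zones removed form a hairpin:
to extend it, follow each slope until it first reaches vertical distance $r_i$
from the turning vertex, and then continue vertically. The zigzag is determined
by its sequence of cores and hairpins. Apply \eqref{core} and
Lemma~\ref{hairpin}.
\end{proof}

To \df{cut at a level} is to delete the cut edge at that level if there is one,
and otherwise to split the slope at a fold spanning the level. Suppose the
level is uniform among $D$ choices, the slope has no fold deeper than $\ell$,
and the parts on either side have height at least $\ell$. A given fold with
depth in $[h,2h)$ is chosen with probability at most $2h/D$. With ranges
$\max\{1,h/4\}$, its middle slope and two turning vertices contribute
$L^C/Z(h)$ to \eqref{cutbound}. A given cut edge is chosen with probability
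$1/D$. Summing over dyadic $h$ and using \eqref{Z}, such a cut contributes on
average a factor at most
\begin{equation}\label{level}
\frac{L^C\ell}{D\,Z(\ell)} .
\end{equation}

\begin{lemma}\label{all}
The SAWs of diameter at most $10R$ have weight at most $\exp(L^C)$.
\end{lemma}

\begin{proof}
By the Hammersley--Welsh decomposition \cite{HW}, a SAW is determined by two
zigzags whose slopes have strictly decreasing heights, with total length one
more than its own. It suffices to bound the weight of such zigzags with all
heights in $[h,2h)$, and to multiply over dyadic $h$. For $k$ slopes,
\eqref{cutbound} gives $RL^{Ck}$. In its proof, group the $i$th core with the
adjacent hairpins, for each even $i<k$. Each group determines the height of a
slope, so the groups can occur in only one order. We may therefore divide by
$\lfloor(k-1)/2\rfloor!$, and sum over $k$.
\end{proof}

\section{Tame walks}\label{sec:tame}

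From now on walks have diameter at most $10R$, unless stated otherwise. A set
is \df{negligible} if its weight is at most $\exp(-K^c)$. By Lemma~\ref{all},
the walks and polygons that contain a member of a negligible set form a
negligible set.

An \df{$\ell$-ramp} is a bridge with no fold deeper than $\ell$, in which
\begin{equation}\label{lean}
y_j\ge y_i+\ell\quad\Longrightarrow\quad x(\omega_j)>x(\omega_i).
\end{equation}
A walk or polygon is \df{tame} if, in every frame and for all integers
$\ell,\rho\in[1,R]$, it contains none of the following:
\begin{itemize}
\item[(T1)] a bridge with more than $KZ(R)$ cut edges;
\item[(T2)] a bridge with more than $K^2(R/\rho)^2$ folds of depth at least $\rho$;
\item[(T3)] an $\ell$-ramp of height at least $K\ell$.
\end{itemize}

\begin{lemma}\label{tame}
The walks and polygons that are not tame are negligible.
\end{lemma}

\begin{proof}
(T1). The renewal process of Section~\ref{sec:def} makes on average at most
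$CZ(R)$ steps below height $20R$. By Markov's inequality and independence, it
makes $k$ such steps with probability at most $2e^{-ck/Z(R)}$.

(T2). Split at any $k=\sqrt K$ of the folds. There are at least
$(K^{3/2}R^2/\rho^2)^k$ choices. By \eqref{Z} and \eqref{cutbound}, the
resulting zigzags have weight at most $CR(L^CR/\rho)^{2k}$.

(T3). Let $D=\sqrt K\ell$. Let $\cR$ be the set of bridges with height in
$[D/4,5D]$ that satisfy \eqref{lean} for vertices at least $\ell$ from the top
and bottom. Trim the start of a member of $\cR$ at range $\ell$, reflect the
core in a vertical line, and attach it by an upward step to the end of another
member. The resulting bridge and the height of the mark determine the two
parts. A given bridge cannot have possible marks $z,z'$ with
$4\ell\le z'-z\le D/8$. Indeed, between heights $z+\ell$ and $z+2\ell$ it would
have to move both left and right. It therefore has at most $C\ell$ possible
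marks, so that $w(\cR)\sum w\phi\le CZ(D)$. Since
$w(\cR)\le Z(\ell)\sum w\phi$, we obtain
$$
w(\cR)\le C\sqrt{Z(\ell)Z(D)}\le CZ(\ell)\sqrt{D/\ell}.
$$
A ramp as in (T3) contains one of height $(2k+1)D$, where $k=\sqrt K/3$. Cut
this at a uniform level in each window $((2i-1)D,2iD)$, $1\le i\le k$. The long
slopes lie in $\cR$, even after their zones are replaced. By \eqref{level},
such ramps have weight at most $CR(L^C\sqrt{\ell/D})^k\le CR\,2^{-k}$.
\end{proof}

An arc \df{oscillates} by $\ell$ in a coordinate if that coordinate increases
by more than $\ell$ along one sub-arc, and decreases by more than $\ell$ along
another.

\begin{lemma}\label{osc}
In any frame, a tame arc of diameter at least $K^3\ell$ oscillates by $\ell$ in
$x$ or in $y$.
\end{lemma}

\begin{proof}
Otherwise we may choose signs so that neither coordinate ever decreases by more
than $\ell$. Suppose that along some sub-arc one coordinate increases by
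$100K\ell$ and the other has no net increase. The latter then varies by at most
$2\ell$. In a frame at $45^\circ$ to the present one, the sub-arc contains a
$10\ell$-ramp of height $10K\ell$. If there is no such sub-arc, take $y$ to be
the coordinate of larger range. The arc then contains a $100K\ell$-ramp of
height $100K^2\ell$. Both cases contradict (T3).
\end{proof}

\section{Crests}\label{sec:crest}

Fix a frame and a constant $a>0$, on which $C$ may depend. Set
$$
\rho=RK^{-a},\qquad\theta=RK^{-3a-3},\qquad Z=Z(R).
$$
A \df{cap} is an ascending slope followed by a descending slope, both of height
at least $4\theta$. It is \df{clean} if, between its first and last visits to
within $\theta$ of its maximal height, it does not go below either endpoint. A
\df{crest} is a zigzag consisting of a clean cap with an upward zone of height
less than $\theta$ attached at each end. We call these zones \df{hooks}, and
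write $\Delta(A)$ for the displacement from the start to the end of a crest
$A$. Applying Lemma~\ref{cut}, with the range at each hook comparable to its
height, gives
\begin{equation}\label{crests}
w(\text{crests})\le K^CZ .
\end{equation}

\begin{lemma}\label{decomp}
Let $\cX$ be a set of tame polygons or of tame bridges, each containing $4m+1$
disjoint arcs that oscillate by $\rho$ in $y$. Let $\cA$ be the set of crests
contained in members of $\cX$. For bridges,
$$
w(\cX)\le R\bigl(K^Cw(\cA)/Z\bigr)^m,
$$
and for polygons,
$$
w(\cX)\le (K^C/Z)^m\max_z\sum_{\substack{A_1,\dots,A_m\in\cA\\
\sum\Delta(A_i)=z}}\ \prod_iw(A_i).
$$
\end{lemma}

\begin{proof}
A polygon is a zigzag with two slopes, one being a shortest arc from its
highest to its lowest height. In either case, while there are fewer than $4m$
slopes, one of them contains an oscillating arc, and we split it at a fold of
depth at least $\rho$. We obtain $2m$ consecutive caps whose slopes have height
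at least $\rho$.

Each of these caps contains a clean cap, after at most one more split. If
neither slope has a fold of depth $\rho/2$ or more, the cap is already clean.
Otherwise suppose, by symmetry, that the ascending slope has such a fold
$(s,t)$. Consider the cap formed by that slope up to time $t$. If it is not
clean, then before time $s$ the slope descends from height $y_s-\theta$ to
below $y_t$. This descent is spanned by a fold of the slope stopped at $s$,
which is also a fold of the whole slope. Its depth is at least
$y_s-y_t-\theta$. Repeat the argument with this earlier fold. By (T2) and the
choice of $\theta$, we reach a clean cap before the depth falls to $\rho/4$.

Do this in every second cap. We obtain a zigzag with at most $6m+1$ slopes,
each of height at least $\rho/4$, containing $m$ non-adjacent clean caps. Trim
the slopes next to these caps at range $\theta$, and regard the zones as hooks.
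What remains between two crests is a trimmed zigzag. If it has $k$ slopes, its
total $w\phi$ is at most $K^{Ck}/Z$, by Lemma~\ref{cut} and \eqref{Z}. For a
bridge, the two end pieces contribute $K^{Ck}$ each. For a polygon, the pieces
between the crests determine $\sum\Delta(A_i)$.
\end{proof}

Let $A,A'$ be crests starting at the origin, and let $\bar A'$ be the
reflection of $A'$ in the line $y=0$. Call $v\in\ZZ^2$ \df{allowed} if the
bottom of $\bar A'+v$ is at most $\theta/4$ below the top of $A$. Let
$\Gamma(A,A')$ be the set of allowed $v$ for which $A$ and $\bar A'+v$ are
disjoint but joined by an edge. The \df{summit} of $\bar A'$ is the maximal arc
through its apex that stays within height $\theta/5$ of the apex.

\begin{lemma}\label{path}
There is a continuous path, within distance $1$ of $\Gamma(A,A')$, whose convex
hull contains a translate of $-\Sigma$, where $\Sigma$ is the summit of
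$\bar A'$.
\end{lemma}

\begin{proof}
Colour $v$ black if it is not allowed or if $A$ meets $\bar A'+v$, and white
otherwise. The black cluster of the non-allowed half-plane is bounded from
above by a doubly infinite dual path. If $z$ is the apex of $A$, then
$z-\bar A'$ belongs to this cluster. Its connected subset $z-\Sigma$ lies at
least $\theta/20$ above the half-plane. Draw a horizontal line midway between
them. One excursion of the dual path above this line encloses $z-\Sigma$, and
the white vertices along that excursion lie in $\Gamma(A,A')$.
\end{proof}

For a random crest $A$, write $d(A)=\log Z-F(A)$ and
$d(A\mid Y)=\log Z-F(A\mid Y)$. By \eqref{crests}, both are at least
$-C\log K$.

\begin{lemma}\label{key}
Let $A$ be a random crest and $Y$ a random vector with $|Y|\le KR$, not
necessarily independent. Let $A'$ be a copy of $A$ independent of $(A,Y)$, and
let $\gamma$ be any random element of $\Gamma(A,A')$. Then
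$$
H(Y+\gamma\mid A,A')\le H(Y+\Delta(A))+d(A)+d(A\mid Y)+C\log K .
$$
\end{lemma}

\begin{proof}
Place the two walks as $Y+A$ and $Y+\gamma+\bar A'$. Condition on the interval
$[k\theta/4,(k+1)\theta/4)$ containing the top of $Y+A$, and let $S$ be the
strip $|y-k\theta/4|\le\theta/4+1$. Since its cap is clean, each walk is doubly
extendable: follow it both ways until it reaches the nearer of the heights at
which the cap ends, and continue vertically. Condition also on whether $A$ runs
rightwards, and reverse $\bar A'$ if necessary so that it runs the same way.
Up to a reflection we now have a contact.

By cleanliness, every crossing is a bridge of height at most $CR$ with a hook
at each end. As in \eqref{crests}, we may take $T=K^CZ$. The mutual information
of the two placed walks is at most $CL$, since $A'$ is independent of $(A,Y)$.
Apply Lemma~\ref{switch} and average over the conditioning, which has entropy
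at most $C\log K$. We obtain
\begin{multline*}
\bigl[H(Y)+F(A\mid Y)\bigr]+\bigl[F(A')+H(Y+\gamma\mid A')\bigr]\\
\le H(Y)+H(Y+\Delta(A))+2\log Z+C\log K,
\end{multline*}
which implies the claim.
\end{proof}

\begin{lemma}\label{thin}
For every $b>0$ there exists $b'$ such that the SAWs of diameter at least
$RK^{-b}$ lying in a strip of width $W=RK^{-b'}$, in any direction, are
negligible. No upper bound on the diameter is needed.
\end{lemma}

\begin{proof}
First consider diameters at most $10R$. After doubling $W$, it suffices to
treat each of $CR$ directions separately. Choose a frame in which the strip
makes an angle between $22.5^\circ$ and $67.5^\circ$ with the horizontal. We
may assume the walk is tame. It contains a bridge of height $cRK^{-b}$, and
this contains $4K+1$ disjoint arcs of diameter $RK^{-b-2}$. By Lemma~\ref{osc}
and the direction of the strip, each arc oscillates in $y$ by
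$\rho=RK^{-b-6}$, provided $b'\ge b+7$.

Let $\cA$ be the set of crests that fit in the strip, and let $A\in\cA$ have
law proportional to $w$. Let $Y$ be independent and uniform in an $R\times W$
rectangle parallel to the strip. Then $H(Y+\Delta(A))\le H(Y)+C$. The summit of
$\bar A'$ lies in the reflected strip, whose direction differs by at least
$45^\circ$. By Lemma~\ref{path}, for large $b'$ the set $\Gamma(A,A')$ contains
$c\theta/W$ points that give disjoint translates of the rectangle. Take
$\gamma$ uniform on these points. Lemma~\ref{key} gives
$$
\bigl(w(\cA)/Z\bigr)^2\le K^CW/\theta,
$$
with $C$ independent of $b'$. For large $b'$, Lemma~\ref{decomp} with $m=K$
bounds the weight of our bridges by $R\,2^{-K}$.

A larger walk may be divided into arcs of diameter between $R$ and $10R$. Each
belongs to the negligible set just considered, and we sum a geometric series.
\end{proof}

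\section{The upper bound}\label{sec:upper}

Lemma~\ref{key} will show that the displacement of several crests is almost
invariant under adding an element of $\Gamma$. The next lemma converts this
into a lower bound on its entropy.

\begin{lemma}\label{sum}
Let $\Gamma\subset\ZZ^2$ have diameter at most $KR$. Suppose that
$H(Y+\gamma)\le H(Y)+\kappa$ for every $\Gamma$-valued $\gamma$ independent of
$Y$. For fixed $N$ and large $R$,
$$
H(Y)\ge\log|\Gamma+\Gamma|-2N\kappa-6L/N .
$$
\end{lemma}

\begin{proof}
Let $h_j$ be the largest entropy of a sum of $j$ independent $\Gamma$-valued
variables. Since $h_N\le3L$, there is $j<N$ with $h_{j+1}-h_j\le3L/N$. Let
$U,U'$ be independent sums attaining $h_j$. Independently of these, choose a
pair $\gamma,\gamma'\in\Gamma$ whose sum is uniform on $\Gamma+\Gamma$. Then
\begin{align*}
\log|\Gamma+\Gamma|&\le H(U+U'+\gamma+\gamma')\\
&\le H(U+U')+I(\gamma,\gamma';U+\gamma,U'+\gamma')
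\le h_{2j}+2(h_{j+1}-h_j).
\end{align*}
By \eqref{KV}, $h_{2j}\le H(Y)+2j\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(i), upper bound]
It suffices to treat polygons with diameter in $[R,2R)$. Fix $N$, let $m=N^2$,
and take $a=4$ in Section~\ref{sec:crest}. By Lemmas~\ref{tame}
and~\ref{thin}, we may assume that the polygon is tame, and that each of its
arcs of diameter at least $\theta/10$ has three points spanning a triangle of
area at least $R^2K^{-C}$. It contains $8m+2$ disjoint arcs of diameter $R/K$.
By Lemma~\ref{osc} and symmetry, we may assume that half of them oscillate by
$\rho$ in $y$. Let $\cA$ be as in Lemma~\ref{decomp}. Fix $z$, and define
$\delta$ by
$$
e^{-\delta}=Z^{-m}\sum_{\sum\Delta(A_i)=z}\ \prod_iw(A_i).
$$
We need a lower bound on $\delta$, and may assume $\delta\le2L$.

For $A,A'\in\cA$, the path of Lemma~\ref{path} has three points spanning a
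triangle of area $R^2K^{-C}$ or more. It therefore has two sub-paths
$\beta,\beta'$ whose displacements $v,v'$ span a parallelogram of at least that
area. The map $(s,t)\mapsto\beta(s)+\beta'(t)$ induces a map of degree $\pm1$
from a torus to $\RR^2/(\ZZ v+\ZZ v')$, which must be onto. Consequently
\begin{equation}\label{area}
|\Gamma(A,A')+\Gamma(A,A')|\ge R^2K^{-C}.
\end{equation}

Let $(A_1,\dots,A_m)$ have law proportional to the terms of the above sum, and
put $Y_i=\Delta(A_1)+\dots+\Delta(A_i)$. Then
$F(A_1,\dots,A_m)=m\log Z-\delta$. The first $i$ crests determine $Y_i$, and so
do the last $m-i$. Their mutual information is thus at least $H(Y_i)$, and
\eqref{crests} gives
\begin{equation}\label{delta}
\delta\ge H(Y_i)-o(L),\qquad 0\le i\le m .
\end{equation}
The numbers $\eta_i=d(A_i\mid A_1,\dots,A_{i-1})$ have sum $\delta$, and
$H(Y_0)=H(Y_m)=0$. Hence for some $i$,
$$
H(Y_i)-H(Y_{i-1})+3\eta_i\le6L/m .
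$$
Set $A=A_i$ and $Y=Y_{i-1}$. We have $d(A)\le d(A\mid Y)\le\eta_i$, and
$I(A;Y)=d(A\mid Y)-d(A)\le\eta_i+o(L)$. By Lemma~\ref{key},
$$
H(Y+\gamma\mid A,A')-H(Y\mid A)\le6L/m+o(L)
$$
for every choice of $\gamma$. Given $(A,A')$, choose $\gamma$ independent of
$Y$ so as to maximize the conditional entropy of $Y+\gamma$. Apply
Lemma~\ref{sum} conditionally on $(A,A')$ and average. By \eqref{area},
$$
H(Y)\ge H(Y\mid A)\ge 2L-12NL/m-6L/N-o(L).
$$
Thus $\delta\ge(2-18/N-o(1))L$ by \eqref{delta}. Lemma~\ref{decomp} completes
the proof, since $N$ is arbitrary.
\end{proof}

\section{The lower bound}\label{sec:lower}

We use the usual coordinates, and write $f\gtrsim g$ if $f\ge K^{-C}g$. Let
$R_0=R$. By Lemma~\ref{thin}, we may choose $R_1,R_2,R_3\gtrsim R$ successively,
with $R_{i+1}\le R_i/K$, so that SAWs of diameter at least $R_i/10$ in a strip
of width $22R_{i+1}$ are negligible. Let $\cG_i$ be the set of bridges with
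diameter at most $R_i/10$ and height at least $R_{i+1}$.

\begin{lemma}\label{bridges}
For $i=0,1,2$, we have $w(\cG_i)\gtrsim Z$.
\end{lemma}

\begin{proof}
Let $h=2R_{i+1}$, and let $q$ be the weight of all bridges with height in
$[h/2,11h]$. Split a bridge of height at least $h$, and of any diameter, at
folds of depth at least $h$ until no slope has such a fold. While a slope has
height above $10h$, cut it at a uniform level between $4h$ and $5h$ from its
start. Apart from the middle slopes created by these cuts, all slopes now have
height in $[h,10h]$.

By the choice of $R_{i+1}$, Lemma~\ref{hairpin} holds for $r\le h$ without a
restriction on the diameter. So therefore do \eqref{cutbound} and
\eqref{level}, for ranges at most $h/4$. The total weight of all bridges is
thus at most
$$
CZ(h)+\sum_{k\ge1}q^k\bigl(L^C/Z(h)\bigr)^{k-1}.
$$
Since it is infinite, $q\ge Z(h)L^{-C}\gtrsim Z$. The bridges counted by $q$
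that have diameter above $R_i/10$ are negligible.
\end{proof}

A \df{corner} is a SAW whose first vertex is lowest and whose last vertex is
rightmost. The coordinates of its displacement are its \df{run} and \df{rise}.
We shall repeatedly join walks by new cut edges. By (T1), there are $O(KZ)$
choices for each such edge in a tame result. The other results remain
negligible when counted with polynomial multiplicity.

\begin{lemma}\label{corners}
There are two sets of corners, called tall and wide, each of weight
$\gtrsim Z$, with the following properties. Each corner has diameter at most
$R$, and rise and run at least $R_2/2$. Every tall corner has larger rise and
smaller run than every wide corner.
\end{lemma}

\begin{proof}
Choose three members of $\cG_0$ independently, with probabilities proportional
to $w$. Define the overhang at an end of a bridge to be the distance by which
the bridge extends to the right of that end. With probability at least $1/12$,
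the smaller overhang of the second bridge is at least the overhang at the end
of the first and at the start of the third. In that case, join the first to the
second by the steps up, right, up, and the second to the third by up, left, up.
We obtain bridges of weight $\gtrsim Z$ whose rightmost vertices are at least
$R_1$ from the top and bottom. We may assume that their arcs of diameter at
least $R_1/10$ have width at least $R_2$.

Divide such a bridge at its last rightmost vertex, and trim both parts there,
horizontally, at range $R_2$. Trimming makes sense for these parts although
they need not be horizontal bridges. As in Lemma~\ref{cut}, the two zones form
a hairpin. Up to reflection and reversal, both cores are corners with rise at
least $0.9R_1$. By Lemma~\ref{hairpin}, these corners satisfy
$\sum w\phi\gtrsim1$. Append to each, by one horizontal edge, a member of
$\cG_1$ rotated to run horizontally. The mark determines the junction, as in
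\eqref{core}. We thus obtain corners of weight $\gtrsim Z$, with rise at least
$R_1/2$ and run at least $R_2$.

By the pigeonhole principle, we may suppose that their displacements lie in a
single square of side $R_3/2$. To make a tall corner, prepend a member of
$\cG_2$ that does not end to the right of its start. To make a wide corner,
append a rotated member of $\cG_2$ that does not end above its start. Each
operation multiplies the weight by a factor $\gtrsim1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(i), lower bound]
Reflect a wide corner in a horizontal line, and join its starting point by an
upward edge to the start of a tall corner. Call the result a \df{half}. There
are at most $CR^2$ possible displacements between the ends of a half. By the
Cauchy--Schwarz inequality, quadruples of corners forming two halves with equal
displacements have weight $\gtrsim Z^4R^{-2}$. Rotate the second half through
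$180^\circ$, and join it to the first by two horizontal edges.

Let the left and right joining edges cross the lines $y=y_1$ and $y=y_2$, and
let the top and bottom ones cross $x=x_1$ and $x=x_2$. By Lemma~\ref{corners},
$x_1<x_2$ and $y_1<y_2$. The four corners lie in the quadrants
\begin{gather*}
\{x<x_1,\ y>y_1\},\qquad\{x>x_1,\ y>y_2\},\\
\{x<x_2,\ y<y_1\},\qquad\{x>x_2,\ y<y_2\},
\end{gather*}
which are disjoint. We have therefore constructed a polygon, with diameter
between $R_2/2$ and $10R$.

It remains to bound the number of ways in which a tame polygon can arise.
Orient it clockwise. In any construction, the left joining edge is the leftmost
edge crossing its level. At levels less than $R_2/2$ above it, the leftmost
crossing belongs to the following corner. At levels less than $R_2/2$ below it,
the leftmost crossing belongs to the preceding corner. Hence, if two candidates
for the left joining edge differ in height by less than $R_2/2$, the arc from
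the lower to the higher stays between their levels. The candidates in a window
of that height are thus cut edges of a single bridge. By (T1), there are at
most $K^CZ$ candidates in all. The same holds for the other three joining edges.

The polygons of diameter at least $R_2/2$ therefore have weight
$\gtrsim R^{-2}$. Since $R_2=R^{1-o(1)}$, this proves the lower bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{APPP}
E.~Arik\"ok, C.~Panagiotis, N.~Pischke, and T.~Powell, \emph{Quantitative
sub-ballisticity of self-avoiding walk on $\ZZ^d$}, arXiv:2610.40520 (2026).

\bibitem{DGHM}
H.~Duminil-Copin, S.~Ganguly, A.~Hammond, and I.~Manolescu, \emph{Bounding the
number of self-avoiding walks: Hammersley--Welsh with polygon insertion}, Ann.
Probab. \textbf{48} (2020), 1644--1692.

\bibitem{DH}
H.~Duminil-Copin and A.~Hammond, \emph{Self-avoiding walk is sub-ballistic},
Comm. Math. Phys. \textbf{324} (2013), 401--423.

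\bibitem{DS}
H.~Duminil-Copin and S.~Smirnov, \emph{The connective constant of the honeycomb
lattice equals $\sqrt{2+\sqrt2}$}, Ann. of Math. \textbf{175} (2012),
1653--1665.

\bibitem{GHP}
G.~R. Grimmett, A.~E. Holroyd, and Y.~Peres, \emph{Extendable self-avoiding
walks}, Ann. Inst. Henri Poincar\'e D \textbf{1} (2014), 61--75.

\bibitem{Ham}
J.~M. Hammersley, \emph{The number of polygons on a lattice}, Proc. Cambridge
Philos. Soc. \textbf{57} (1961), 516--523.

\bibitem{HW}
J.~M. Hammersley and D.~J.~A. Welsh, \emph{Further results on the rate of
convergence to the connective constant of the hypercubical lattice}, Quart. J.
Math. Oxford \textbf{13} (1962), 108--110.

\bibitem{Hd}
A.~Hammond, \emph{An upper bound on the number of self-avoiding polygons via
joining}, Ann. Probab. \textbf{46} (2018), 175--206.

\bibitem{KV}
V.~A. Kaimanovich and A.~M. Vershik, \emph{Random walks on discrete groups:
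boundary and entropy}, Ann. Probab. \textbf{11} (1983), 457--490.

\bibitem{Kes}
H.~Kesten, \emph{On the number of self-avoiding walks}, J. Math. Phys.
\textbf{4} (1963), 960--969.

\bibitem{LSW}
G.~F. Lawler, O.~Schramm, and W.~Werner, \emph{On the scaling limit of planar
self-avoiding walk}, Proc. Sympos. Pure Math. \textbf{72} (2004), 339--364.

\bibitem{Lu}
Z.~Lu, \emph{A power improvement of the Hammersley--Welsh bound for
square-lattice self-avoiding walks}, arXiv:2612.12470 (2026).

\bibitem{Mad}
N.~Madras, \emph{A rigorous bound on the critical exponent for the number of
lattice trees, animals, and polygons}, J. Statist. Phys. \textbf{78} (1995),
681--699.

\bibitem{MS}
N.~Madras and G.~Slade, \emph{The Self-Avoiding Walk}, Birkh\"auser, Boston,
1993.

\bibitem{OAI}
OpenAI, \emph{Mass and covering exponents for fixed-length honeycomb walks},
preprint (2026), github.com/openai/math.

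\bibitem{TV}
T.~Tao and V.~Vu, \emph{Additive Combinatorics}, Cambridge University Press,
2006.

\end{thebibliography}

\end{document}
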